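\documentclass[oneside]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\car}{\curvearrowright}
\DeclareMathOperator{\Act}{Act}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}

\title{Polynomial dimension and hyperfiniteness of generic Cantor actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the generic Cantor action is hyperfinite for a class of groups
which contains every countable solvable group, every finitely generated linear
group, and every group locally of finite asymptotic dimension. This extends a
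theorem of Iyer and Shinko. The main tool is a finite injury construction, which
also shows that polynomial Borel dimension growth with polynomial control
implies hyperfiniteness for graphs of bounded degree. Consequently, Weiss's
question has a positive answer for $\Z\wr\Z$, for all finitely generated
metabelian groups, and for the first Grigorchuk group.
\end{abstract}
\maketitle

Throughout, $\Gamma$ denotes a countable discrete group.

\section{Introduction}

A countable Borel equivalence relation (CBER) is \textbf{hyperfinite} if it is
an increasing union of Borel equivalence relations with finite classes. We call
a Borel action or a Borel graph hyperfinite if its orbit relation or its
connectedness relation is. Weiss asked whether all Borel actions of amenable
groups are hyperfinite. This is known for polycyclic groups \cite{CJMST23}, and
the next test case has been $\Z\wr\Z$ (see \cite[Section 1]{GMRS26}).

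A companion problem concerns the Polish space $\Act(\Gamma)$ of
\textbf{Cantor actions}, that is, continuous actions $\Gamma\car2^\N$.

\begin{qn}[{\cite[Problem 8.0.16]{FKSV23}}]\label{qn}
For exact $\Gamma$, do the hyperfinite actions form a comeager subset of
$\Act(\Gamma)$?
\end{qn}

Iyer and Shinko \cite{IS25} proved that they do when $\Gamma$ is
\textbf{locally of finite asymptotic dimension}, meaning that each finitely
generated subgroup has finite asymptotic dimension. They point out that this
leaves open solvable groups as simple as $\Z\wr\Z$.

We weaken their hypothesis in two ways: we allow extensions, and we allow the
dimension to grow with the scale. A countable group $N$ has \textbf{polynomial
dimension} if there is a constant $C$ with the following property. For every
finite symmetric $S\subseteq N$ containing $1$ and all large $r$, one can color
$N$ with $r^C$ colors so that every monochromatic set which is connected by the
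steps $\gamma\mapsto s\gamma$, $s\in S^r$, has at most $2^{r^C}$ elements. This
is a form of Dranishnikov's polynomial dimension growth \cite{Dra06} with a
bound on the size of the pieces.

\begin{thm}\label{main}
Suppose that $\Gamma$ has normal subgroups
$\Gamma=N_0\ge N_1\ge\dots\ge N_\ell$, where $\ell\ge0$, such that each
$N_i/N_{i+1}$ is locally of finite asymptotic dimension and $N_\ell$ has
polynomial dimension. Then
$\{\mathbf a\in\Act(\Gamma):\text{$\mathbf a$ is hyperfinite}\}$ is comeager.
\end{thm}

The theorem of \cite{IS25} is the case $\ell=1$, $N_1=1$. Taking $N_\ell=1$
gives all countable solvable groups, and all iterated wreath products of groups
locally of finite asymptotic dimension. Taking $\ell=0$ gives all finitely
generated linear groups over any field (Proposition~\ref{linear}).

The part of the proof which deals with polynomial dimension is purely Borel.
Given a coloring of a graph, its \textbf{$r$-components} are the classes of the
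equivalence relation generated by the pairs of points of equal color at distance
at most $r$. A Borel graph has \textbf{polynomial Borel dimension with exponent
$C$} if for all large $r$, it has a Borel coloring with $r^C$ colors whose
$r$-components have at most $2^{r^C}$ points.

\begin{thm}\label{borel}
Let $G_0\subseteq G_1\subseteq\cdots$ be Borel graphs, each of bounded degree,
which have polynomial Borel dimension with a common exponent. Then
$\bigcup_kG_k$ is hyperfinite.
\end{thm}

The closest earlier result is due to Greb\'ik, Marks, Rozho\v n and Shinko
\cite[Theorem C]{GMRS26}. They obtain hyperfiniteness, with no degree bound,
from colorings with $O(r^b)$ colors and $r$-components of diameter $O(r^a)$,
provided that $ab\le1/4$. They also show that $1/4$ is the limit of their
method. For graphs of bounded degree, Theorem~\ref{borel} allows all $a$ and
$b$, which settles the polynomial case of \cite[Conjecture F(2)]{GMRS26} for
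such graphs. For many amenable groups, it removes the need for genericity
altogether.

\begin{thm}\label{weiss}
\leavevmode
\begin{enumerate}
\item Let $\alpha<1$. An increasing union of Borel graphs, each of which has
balls of size $\exp(O(r^\alpha))$ uniformly in the center, is hyperfinite.
\item If $\Gamma$ is finitely generated and has a nilpotent normal subgroup with
quotient of polynomial growth, then every Borel action of $\Gamma$, free or not,
is hyperfinite.
\end{enumerate}
\end{thm}

Part (1) was known for polynomial growth \cite{BY25} and for $\alpha$ up to
about $0.1523$ \cite[Theorem A]{GMRS26}; the latter paper reports an announced
improvement by Yu to about $0.1716$. It now applies to every Borel action of the
first Grigorchuk group, where one can take $\alpha=0.77$ \cite{Bar98}. Part (2)
covers all finitely generated metabelian groups, including $\Z\wr\Z$ and
$(\Z/2\wr\Z)^2$. By the Tits alternative and the Lie--Kolchin--Mal'cev theorem,
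it also covers all finitely generated amenable linear groups.

We do not settle Question~\ref{qn} for all exact groups.
Remark~\ref{limit} explains where the method stops.

\section{Background}

As in \cite{IS25}, the notation $S\Subset\Gamma$ means that $S$ is a finite
symmetric subset containing $1$. A \textbf{$K$-coloring} is a function with
values in $\{0,\dots,K-1\}$.

An \textbf{entourage} on a standard Borel space $X$ is a reflexive symmetric
Borel relation with countable sections. We write $RR'$ for the composition of
relations, $R^n$ for powers, and $R[A]$ for the set of points related to a point
of $A$. Let $d_R(A,B)$ be the least $n$ such that $R^n[A]$ meets $B$, or
$\infty$ if there is none. The \textbf{$R$-components} of a coloring $c$ are the
classes of the equivalence relation generated by $\{(x,y)\in R:c(x)=c(y)\}$.
Given an action $\Gamma\car X$ and $T\subseteq\Gamma$, we put
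$\widehat T=\{(x,\gamma x):x\in X,\ \gamma\in T\}$, and we say $T$-component for
$\widehat T$-component.

Our constructions quantify only over countable sets and over classes of a CBER,
so they are Borel by the Lusin--Novikov theorem. We also use that a Borel graph
of degree at most $d$ has a Borel proper $(d+1)$-coloring \cite{KST99}.

Genericity enters only through the following property.

\begin{defn}
Let $b:\Gamma\to\N$ have finite image, and let $\Omega\subseteq\Gamma$ be
finite. A function $c$ on a $\Gamma$-set $X$ is \textbf{$\Omega$-modelled on
$b$} if for every $x\in X$ there is $\gamma_0\in\Gamma$ such that
$c(\gamma x)=b(\gamma\gamma_0)$ for all $\gamma\in\Omega$. A Borel action is
\textbf{flexible} if it is free and, for all such $b$ and $\Omega$, it has a
Borel function which is $\Omega$-modelled on $b$.
\end{defn}

\begin{prop}[Iyer--Shinko]\label{flexible}
The flexible actions are comeager in $\Act(\Gamma)$.
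\end{prop}
\begin{proof}
The patterns $(b(\gamma\gamma_0))_{\gamma\in\Omega}$, for $\gamma_0\in\Gamma$,
form a finite locally checkable labelling problem, which $b$ solves on $\Gamma$.
By \cite[Section 3]{IS25}, the Cantor actions on which such a problem has a
continuous solution form a dense open set, and the free actions form a dense
$G_\delta$ set. There are only countably many such problems.
\end{proof}

\section{Towers and finite injury}

In this section, $E$ is a CBER on $X$.

\begin{defn}
A \textbf{tower} for $E$ consists of entourages $R_j$, positive integers $K_j$
and $L_j$, and Borel $K_j$-colorings $c_j$ of $X$, for $j\in\N$, which satisfy
the following. Call the $R_j^{2L_j+3}$-components of $c_j$ the
\textbf{$j$-cells}, let $P_j$ be the relation of lying in the same $j$-cell, and
put $B_j=R_j^{L_j}P_jR_j^{L_j}$. Then
\[
    B_j^2\subseteq R_{j+1}\ \text{ for all $j$},
    \qquad\text{and}\qquad \bigcup_jR_j=E.
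\]
A $(j-1)$-cell $U$ and a $j$-cell $W$ are \textbf{near} each other if
$d_{R_j}(U,W)\le L_j+1$.
\end{defn}

Cells may be infinite. Note that $R_j\cup P_j\subseteq B_j\subseteq R_{j+1}$. In
particular, any two points of a $(j-1)$-cell $U$ are $R_j$-related, so any two
$j$-cells near $U$ are at $d_{R_j}$-distance at most $2L_j+3$. Hence
\begin{equation}\label{one-per-color}
    \text{each $(j-1)$-cell is near at most one $j$-cell of each color.}
\end{equation}

\begin{thm}\label{tower}
Suppose that $E$ has a tower satisfying one of the following.
\begin{enumerate}[label=(\alph*)]
\item $L_j\ge3K_{j+1}$ for all $j$.
\item $L_j\to\infty$, and there are positive integers $C$ and $V_j$ such that
for all $j\ge1$, each $j$-cell is near at most $2^{V_j}$ of the $(j-1)$-cells,
and $K_j,K_{j+1},V_{j+1}\le L_j^C$.
\end{enumerate}
Then $E$ is an increasing union of Borel equivalence relations, each contained
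in some $R_j$.
\end{thm}

For finite cells, case (a) is close to \cite[Theorem C]{GMRS26}, which extends
\cite[Theorem 7.3]{CJMST23}. We will need it for infinite cells. Case (b) is the
main new point.

\subsection*{The construction}
Fix an integer $m\ge1$. At each level $j\ge1$ there are $m$ \textbf{tracks}, on
which we place sets called tiles. Later tiles cover up earlier ones. A $j$-cell
$W$ \textbf{acts} by choosing radii $\rho_1,\dots,\rho_m\in\{0,\dots,L_j\}$ and,
for each $i$, placing the \textbf{tile} $R_j^{\rho_i}[W]$ on track $i$ of level
$j$. The rule for choosing the radii is given later.

Let $U$ be a $(j-1)$-cell. A tile of level $j$ \textbf{touches} $U$ if it meets
$R_j[U]$. It \textbf{cuts} $U$ if it touches $U$ but does not contain $R_j[U]$.
If $d=d_{R_j}(U,W)$, then $R_j[U]\subseteq R_j^{d+2}[W]$, so
\begin{equation}\label{window}
    \text{$R_j^\rho[W]$ touches $U$ iff $\rho\ge d-1$, and cuts $U$ only if
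    $|\rho-d|\le1$.}
\end{equation}
In particular, only tiles of cells near $U$ can touch $U$. At a given moment, a
track of level $j$ is \textbf{good} for $U$ if some tile on it has touched $U$
and the latest such tile did not cut $U$. Otherwise it is \textbf{bad}. An act
\textbf{injures} $U$ if one of its tiles touches $U$, and all $m$ tracks are bad
for $U$ immediately afterwards.

The construction runs in stages $n=1,2,\dots$. At stage $n$, we treat the levels
$j=n,n-1,\dots,1$ in this order. The cells \textbf{called} at this stage are all
the $n$-cells and, for $j<n$, those $j$-cells which have been injured during
this stage. To treat level $j$, we go through the $K_j$ colors in order, and let
all called $j$-cells of the current color act simultaneously. By
\eqref{one-per-color}, cells which act simultaneously are near disjoint sets of
$(j-1)$-cells.

\begin{prop}\label{finite-injury}
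If the radii are chosen by a Borel rule under which each cell is called only
finitely often, then the conclusion of Theorem~\ref{tower} holds.
\end{prop}
\begin{proof}
Write $W_j(x)$ for the $j$-cell of $x$. By \eqref{one-per-color}, each cell is
touched by finitely many tiles, so each track is eventually always good or
always bad for it. Let $j\ge1$. Every tile of level $j$ which contains $x$
touches $W_{j-1}(x)$. Each track has such a tile, since $W_j(x)$ acts at stage
$j$. Thus there is a unique last tile containing $x$ on track $i$ of level $j$.
Let $Q_j^i$ be the relation of having the same last tile there. It is a Borel
equivalence relation contained in $B_j$. If track $i$ ends up good for
$W_{j-1}(x)$, then $R_j[x]$ lies in one $Q_j^i$-class.

We claim that for every $x$, there are infinitely many $j$ such that some track
ends up good for $W_{j-1}(x)$. Suppose that there is no such $j\ge j_0$, where
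$j_0\ge1$. Let $n_j\ge j$ be the last stage at which a tile of level $j$ touches
$W_{j-1}(x)$. For $j\ge j_0$, the last act which touches $W_j(x)$ leaves all
tracks bad, and so injures $W_j(x)$. Therefore $W_j(x)$ is called at stage
$n_{j+1}$, and its tiles then touch $W_{j-1}(x)$. This gives $n_j\ge n_{j+1}$.
Hence $n_{j_0}\ge n_j\ge j$ for all $j\ge j_0$, which is absurd.

We now select one track on each $E$-class, in the spirit of
\cite[Section 7]{CJMST23}. Let $I(x)$ be the set of $i$ such that for every
finite $A\subseteq[x]_E$, there are infinitely many $j$ for which $B_{j-1}[A]$
lies in one $Q_j^i$-class. This set depends only on $[x]_E$. For large $j$ we
have $A\subseteq B_{j-1}[x]$, and hence $B_{j-1}[A]\subseteq R_j[x]$. Since
there are only $m$ tracks, the claim shows that $I(x)\ne\varnothing$. Let $Q_j$
be the Borel equivalence relation which agrees with $Q_j^{\min I(x)}$ on each
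class $[x]_E$.

Let $F_0$ be equality. Obtain $F_j$ from $F_{j-1}$ by merging, for each
$Q_j$-class, all the $F_{j-1}$-classes contained in it. By induction,
$F_{j-1}\subseteq F_j\subseteq F_{j-1}\cup Q_j\subseteq B_j\subseteq R_{j+1}$.
If $x\mathrel Ey$, then for some $j$ the set $B_{j-1}[\{x,y\}]$ lies in one
$Q_j$-class. This set contains the $F_{j-1}$-classes of $x$ and $y$, so
$x\mathrel{F_j}y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tower}(a)]
Take $m=1$, and let each cell use the radius $3(t-1)$ when it acts for the
$t$-th time. By \eqref{window}, a given $j$-cell cuts a given $(j-1)$-cell at
most once. Every injury involves a cut, so by \eqref{one-per-color}, each
$(j-1)$-cell is injured at most $K_j$ times. Thus at every moment of the
construction, each $j$-cell has been called at most $K_{j+1}+1$ times. The radii
it needs are therefore at most $3K_{j+1}\le L_j$, and
Proposition~\ref{finite-injury} applies.
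\end{proof}

In case (b), a cell may act far more often than there are radii. We compensate
by using many tracks, which makes injuries rare. The radii are found by
derandomizing geometric radii, as used in \cite{LS93}, with a pessimistic
estimator in the sense of \cite{Rag88}.

Suppose that at some moment a cell $U$ has $g$ good tracks and has been injured
$h$ times. Its \textbf{weight} at that moment is
\[
    w(U)=2^h\bigl(1+L_j^{-g/4}\bigr),
    \qquad\text{where $U$ is a $(j-1)$-cell.}
\]
Put $\delta_j=2L_j^{-m/4}$.

\begin{lem}\label{drift}
Suppose that $L_j$ is large enough in terms of $m$. Then there is a probability
distribution on $\{0,\dots,L_j\}^m$ with the following property. If a $j$-cell
$W$ acts with radii drawn from it, then for every $(j-1)$-cell $U$ near $W$,
whatever its current state, the new weight $w'(U)$ satisfies
$\mathbb E[w'(U)]\le(1+\delta_j)w(U)$.
\end{lem}
\begin{proof}
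Put $a=L_j^{1/4}$, and assume that $a\ge48m$ and $me^{-a^2}\le a^{-m}/3$. We
first ignore the upper bound on the radii, and take them independent with
$\mathbb P(\rho_i\ge t)=(1-a^{-2})^t$ for $t\in\N$. Let $q$ be the probability
that a given tile touches $U$, and $p$ the probability that it cuts $U$. By
\eqref{window}, we have $p\le3a^{-2}q$, so
\[
    pa\le\frac q{16m}.
\]
Let $g$ and $g'$ be the numbers of good tracks before and after the act. Put
$f=a^{-g}$ and $f'=a^{-g'}$, and let $J$ be the indicator of an injury to $U$.
Since $f'=1$ whenever $J=1$,
\[
    \frac{w'(U)}{w(U)}=\frac{1+f'+2J}{1+f}.
\]
A bad track turns good with probability $q-p$, and a good track turns bad with
probability $p$. By independence,
\[
    \mathbb E[f']
    =f\bigl(1-(q-p)(1-a^{-1})\bigr)^{m-g}\bigl(1+p(a-1)\bigr)^g
    \le f\Bigl(1-\frac q2\Bigr)^{m-g}\Bigl(1+\frac q8\Bigr).
\]
If $g\ge1$, an injury requires a cut on every good track, which has probability
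$p^g=f(pa)^g$. If $g=0$, then $f=1$, and an injury requires at least one cut,
which has probability at most $mp$. In both cases $\mathbb E[J]\le qf/16$.

For $g<m$, these bounds give
\[
    \mathbb E[f'+2J]
    \le f\Bigl(\Bigl(1-\frac q2\Bigr)\Bigl(1+\frac q8\Bigr)+\frac q8\Bigr)\le f.
\]
For $g=m$, they give $\mathbb E[f'+2J]\le2f=f+a^{-m}$. So in all cases
$\mathbb E[w'(U)/w(U)]\le1+a^{-m}$.

Finally, condition on all radii being at most $L_j=a^4$. This event has
probability at least $1-me^{-a^2}\ge1-a^{-m}/3$. As the ratio of weights is
nonnegative, its conditional expectation is at most
$(1+a^{-m})/(1-a^{-m}/3)\le1+2a^{-m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tower}(b)]
Take $m=12C+4$. After discarding finitely many levels, we may assume that
$L_j\ge16$ and that Lemma~\ref{drift} applies for all $j$. Put $M_j=K_jV_j+3$.
Then
\begin{equation}\label{budget}
    \delta_jK_jM_{j+1}\le2L_j^{-3C-1}\cdot L_j^C\cdot4L_j^{2C}\le\frac12.
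\end{equation}

Each $j$-cell $W$ keeps a number $Z_W(U)$ for every $(j-1)$-cell $U$ near it.
This number starts at $1$. Whenever $W$ acts, it is multiplied by
\[
    \frac{w'(U)}{(1+\delta_j)\,w(U)},
\]
where $w(U)$ and $w'(U)$ are the weights just before and just after the act. The
rule is that $W$ chooses the lexicographically least radii for which
$\sum_UZ_W(U)$ does not increase. Such radii exist by Lemma~\ref{drift}, and
simultaneous acts do not interfere with each other by \eqref{one-per-color}. The
rule is Borel, and it ensures that $Z_W(U)\le2^{V_j}$ at all times.

Fix $n$. We show by downward induction on $j$ that, by the end of stage $n$,
each $j$-cell has been called at most $M_{j+1}$ times. This is clear for
$j\ge n$. Assume it for $j$, and let $U$ be a $(j-1)$-cell. Its weight starts at
$2$, and changes only when one of the at most $K_j$ cells $W$ near it acts. If
$W$ has acted $t_W$ times, then by \eqref{budget},
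\[
    w(U)=2\prod_WZ_W(U)(1+\delta_j)^{t_W}
    \le2\cdot2^{K_jV_j}\cdot e^{\delta_jK_jM_{j+1}}\le2^{K_jV_j+2}.
\]
So $U$ has been injured at most $K_jV_j+2$ times, and hence called at most $M_j$
times. This completes the induction. The bound does not depend on $n$, so
Proposition~\ref{finite-injury} applies.
\end{proof}

\begin{rmk}\label{limit}
The selection of a track in Proposition~\ref{finite-injury} needs the same $m$
at every level. This is why the relation between consecutive levels in (b) is
polynomial, and why Theorem~\ref{borel} asks for a common exponent. Exactness,
or even subexponential growth, comes with no such rate.
\end{rmk}

\section{Polynomial dimension and hyperfiniteness}

We use a standard ball carving argument. For its Borel form, compare
\cite[Theorem D]{GMRS26}.

\begin{lem}\label{carving}
For every $\alpha\in[0,1)$ there is a positive integer $u$ with the following
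property. Let $s\ge2$ be an integer, and let $H$ be a Borel graph in which every
ball of radius $k\ge1$ has at most $2^{sk^\alpha}$ points. Then $H$ has a Borel
$s^u$-coloring whose $1$-components have diameter at most $s^u$ and size at most
$2^{s^u}$.
\end{lem}
\begin{proof}
Choose positive integers $v,w$ with $1+v\alpha<v$ and $1+(1+v+w)\alpha<w$. Put
$a=s^v$, $b=s^w$ and $u=\max(v+1,w)$. Writing $H_k(x)$ for the ball of radius
$k$, we have $|H_a(x)|<2^a$ and $|H_{2ab}(x)|<2^b$. Fix a finite Borel partition
of $X$ into sets whose points are at mutual distance more than $2a$.

Let $Y_0=X$. Given $Y_t$, set $Z=Y_t$ and go through the parts of the partition
in order. For each $x\in Z$ in the current part, take the least $k<a$ with
\[
    |H_{k+1}(x)\cap Z|\le2|H_k(x)\cap Z|.
\]
It exists because $|H_a(x)|<2^a$. Call $H_{k+1}(x)\cap Z$ a block. Give the
color $t$ to $H_k(x)\cap Z$, put the rest of the block into $Y_{t+1}$, and
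delete the block from $Z$. Blocks formed simultaneously are disjoint.

When a point is colored, all its neighbors in $Z$ are deleted with its block. So
each $1$-component of color $t$ lies in one block, and has the required diameter
and size. The blocks partition $Y_t$ and have diameter at most $2a$, and at most
half of each lies in $Y_{t+1}$. Hence
$|Y_t\cap H_{k+2a}(y)|\ge2|Y_{t+1}\cap H_k(y)|$ for all $y$ and $k$. A point
$y\in Y_b$ would therefore have $|H_{2ab}(y)|\ge2^b$. Thus $Y_b=\varnothing$,
and only $b$ colors are used.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{borel}]
We may take the common exponent $C$ to be a positive integer. We first turn the
bound on sizes into a bound on diameters. For a given $k$ and large $r$, take a
coloring $c$ as in the hypothesis. Let $H$ join distinct points of equal color
at $G_k$-distance at most $r$. Apply Lemma~\ref{carving} to $H$ with $\alpha=0$
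and $s=r^C$, and take the product of the resulting coloring with $c$. With
$D=C(u+1)$, this shows that for each $k$, the following holds for all large $r$:
\begin{itemize}
\item[$(*)$] $G_k$ has a Borel $r^D$-coloring whose $r$-components have diameter
at most $r^D$.
\end{itemize}

Let $r_0\ge6$ be large, and put $r_{j+1}=r_j^{3D+1}$. Choose a nondecreasing
sequence $k(j)\to\infty$ which grows so slowly that $G_{k(j)}$ has degree less
than $2^{r_j}$ and satisfies $(*)$ for $r=r_j^3$. Let $c_j$ be the coloring
given by $(*)$, and let $R_j$ be the relation of having $G_{k(j)}$-distance at
most $r_j$. Put $K_j=r_j^{3D}$ and $L_j=r_j$.

Since $r_j(2L_j+3)\le r_j^3$, the $j$-cells have $G_{k(j)}$-diameter at most
$r_j^{3D}$. Since $2(r_j^{3D}+2r_j^2)\le r_{j+1}$, we have
$B_j^2\subseteq R_{j+1}$. So this is a tower for the connectedness relation of
$\bigcup_kG_k$. Every $(j-1)$-cell near a $j$-cell $W$ meets the
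$G_{k(j)}$-ball of radius $r_j^{3D+1}$ around any given point of $W$. We can
therefore take $V_j=r_j^{3D+2}$, and condition (b) of Theorem~\ref{tower} holds
with the constant $(3D+1)(3D+2)$. Each $R_j$ has finite sections, so the
equivalence relations given by that theorem have finite classes.
\end{proof}

\section{Examples of polynomial dimension}

We begin with the amenable examples, where the colorings can be made Borel for
every action.

\begin{proof}[Proof of Theorem~\ref{weiss}(1)]
We may assume that $\alpha\ge0$. Let $G$ be one of the graphs, and let $H$ join
distinct points at $G$-distance at most $r$. For large $r$, Lemma~\ref{carving}
applies to $H$ with $s=r$. So $G$ has polynomial Borel dimension with an
exponent which depends only on $\alpha$. Now apply Theorem~\ref{borel}.
\end{proof}

The next proof uses Linial's color reduction \cite{Lin92}.

\begin{prop}\label{translates}
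Let $S\Subset\Gamma$ and $C\in\N$. Suppose that for all large $r$, there are
$T\Subset\Gamma$ and $F\subseteq\Gamma$ such that
\[
    S^r\subseteq TF,\qquad |F|\le r^C,\qquad
    |T^k|\le2^{r^C\sqrt k}\ \text{ for all $k\ge1$}.
\]
Then for every Borel action $\Gamma\car X$, the Schreier graph of $S$ has
polynomial Borel dimension.
\end{prop}
\begin{proof}
Apply Lemma~\ref{carving} to the Schreier graph of $T^2$, with $\alpha=1/2$ and
$s=2r^C$. Call the resulting $1$-components pieces. Each set $Ty$ is a clique in
that graph, so it meets at most $s^u$ pieces. Hence each ball $S^rx$ meets at
most $q=r^Cs^u$ pieces.

Join two distinct pieces if some point of one is $\widehat{S^r}$-related to some
point of the other. This is a Borel graph on the standard Borel space of pieces,
and its degree is less than $M=2^{s^u}|S|^r+1$. Fix a Borel proper $M$-coloring
of it, and call the color of a piece its name.

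Put $K=\lceil3(q+1)^2\ln M\rceil$. There are sets
$A_0,\dots,A_{M-1}\subseteq\{0,\dots,K-1\}$ such that none is covered by $q$ or
fewer of the others. Indeed, put each number into each set independently with
probability $1/(q+1)$. The probability of failure is then at most
$M^{q+1}\exp(-K/(e(q+1)))<1$.

Color a point $x$ whose piece has name $i$ by the least element of $A_i$ which
is not in $A_{i'}$ for the name $i'$ of any other piece meeting $S^rx$. Then
points of equal color at distance at most $r$ lie in the same piece. So the
$r$-components have size at most $2^{s^u}$. Both $K$ and $s^u$ are bounded by a
polynomial in $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weiss}(2)]
Let $S\Subset\Gamma$ generate $\Gamma$. Let $N$ be normal and nilpotent of class
at most $c$, where $c\ge1$, and let $\Gamma/N$ have growth $O(r^d)$. Bars denote
images in $\Gamma/N$. Choose a section $\sigma:\Gamma/N\to\Gamma$ with
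$\sigma(1)=1$, and put $F=\sigma(\bar S^r)$. Let $U\Subset N$ consist of the
elements $\sigma(\bar sq)^{-1}s\,\sigma(q)$, for $s\in S$ and
$q\in\bar S^{r-1}$, together with their inverses. Both $F$ and $U$ have size
$O(r^d)$. Telescoping gives $S^r\subseteq FU^r$, and taking inverses gives
$S^r\subseteq TF^{-1}$ for $T=U^r$.

By Magnus's theorem \cite[Chapter 5]{MKS66}, the map $x_i\mapsto1+X_i$ embeds
the free nilpotent group of class $c$ and rank $n$ into the ring of
noncommutative integer polynomials in $X_1,\dots,X_n$, modulo the terms of
degree greater than $c$. There are at most $(n+1)^c$ monomials, and the image of
a word of length at most $l$ has coefficients of absolute value at most $l^c$.
So for large $r$ and all $k\ge1$,
\[
    |T^k|\le\bigl(2(rk)^c+1\bigr)^{(|U|+1)^c}\le2^{r^{cd+1}\sqrt k}.
\]
Now apply Proposition~\ref{translates} and Theorem~\ref{borel}.
\end{proof}

Applied to the action of a group on itself, these proofs show that the groups in
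Theorem~\ref{weiss}(2), and finitely generated groups of growth
$\exp(O(r^\alpha))$ with $\alpha<1$, have polynomial dimension. So they can
serve as $N_\ell$ in Theorem~\ref{main}.

We turn to linear groups. A metric space has \textbf{Nagata dimension at most
$d$ with constant $c$} if for every $s>0$, it has a cover by sets of diameter at
most $cs$ such that each set of diameter at most $s$ meets at most $d+1$ of
them. Lang and Schlichenmaier proved that Euclidean buildings and homogeneous
Hadamard manifolds have finite Nagata dimension \cite[Section 3]{LS05}. The
following variant of Ostrand's trick \cite{Ost65} handles many such spaces at
once.

\begin{lem}\label{ostrand}
Let $Y_1,\dots,Y_q$ have Nagata dimension at most $d$ with constant $c$. Let
$T\Subset\Gamma$ and $\lambda>0$. Let $\phi_i:\Gamma\to Y_i$ satisfy
$\dist(\phi_i(\tau\gamma),\phi_i(\gamma))\le\lambda$ for all $\tau\in T$ and
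$\gamma\in\Gamma$. Put $K=q(d+1)+1$. Then $\Gamma$ has a $K$-coloring such that
the image of every $T$-component under every $\phi_i$ has diameter at most
$(2c+2)(K+1)\lambda$.
\end{lem}
\begin{proof}
Take a cover $\mathcal W_i$ of $Y_i$ as in the definition, with
$s=2(K+1)\lambda$. Say that $t\in\{0,\dots,K-1\}$ is blocked at $\gamma$ if
$t\lambda<\dist(\phi_i(\gamma),W)\le(t+1)\lambda$ for some $i$ and some
$W\in\mathcal W_i$. Such a $W$ meets the ball of radius $s/2$ around
$\phi_i(\gamma)$, and it blocks only one value. So at most $q(d+1)$ values are
blocked. Color $\gamma$ by the least value which is not.

If $\gamma$ has color $t$ and $\phi_i(\gamma)\in W\in\mathcal W_i$, then
$\dist(\phi_i(\cdot),W)$ cannot exceed $t\lambda$ along a $T$-path of color $t$
starting at $\gamma$. The bound follows.
\end{proof}

The use of discrete and then archimedean norms below follows the proof by
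Guentner, Tessera and Yu that linear groups have finite decomposition complexity
\cite{GTY12}. We keep track of the bounds.

\begin{prop}\label{linear}
Every countable linear group over a field of finite transcendence degree over
its prime field has polynomial dimension. In particular, so does every finitely
generated linear group.
\end{prop}
\begin{proof}
Let $k$ be the prime field, and let $e\ge1$ bound the transcendence degree. We
show that $C=2e+2$ works. Fix $S\Subset\Gamma$; implied constants may depend on
$S$. A coloring of $\langle S\rangle$ can be copied to its right cosets, so we
may assume that $S$ generates $\Gamma$. By restricting scalars and embedding
$\GL_n$ in $\SL_{n+1}$, we may also assume that $\Gamma\le\SL_n(k(t))$, where
$t=(t_1,\dots,t_e)$ and $n\ge2$. Let $A=\Z[t]$ if $k=\Q$, and $A=k[t]$
otherwise. Choose a nonzero $f\in A$ with $\Gamma\le\SL_n(A[1/f])$.

Consider the following finitely many discrete valuations $v$ of $k(t)$: minus
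the total degree, and the $\pi$-adic valuation for each irreducible factor $\pi$
of $f$ in $A$. For each of them, $\Gamma$ acts isometrically on the Bruhat--Tits
building of $\SL_n$ over the completion. If $o$ is the standard vertex, the
Cartan decomposition gives $-v(g_{ij})\le O(\dist(o,go))$ for every entry
$g_{ij}$ of $g$. Apply Lemma~\ref{ostrand} to the maps
$\gamma\mapsto\gamma^{-1}o$, with $T=S^r$ and $\lambda=O(r)$. We obtain a
coloring with $O(1)$ colors, and positive integers $R,D=O(r)$, such that
\begin{itemize}
\item[$(\dagger)$] if $\gamma,\gamma'$ lie in one $S^r$-component and
$g=\gamma'\gamma^{-1}$, then the entries of $f^Rg$ lie in $A$ and have degree at
most $D$.
\end{itemize}
If $k$ is finite, there are $2^{O(r^e)}$ such $g$, and we are done.

Now let $k=\Q$. Fix a closed cube in $\R^e$ on which $f$ does not vanish, and
take the evenly spaced grid of $(D+1)^e$ points in it. Evaluation at a grid
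point is a homomorphism $\Gamma\to\SL_n(\R)$, and the images of $S$ are bounded
uniformly over the cube. Apply Lemma~\ref{ostrand} to the corresponding maps
$\gamma\mapsto\gamma^{-1}o$ into $\SL_n(\R)/\mathrm{SO}(n)$, again with
$\lambda=O(r)$. This gives a coloring with $O(r^e)$ colors. Take its product
with the first coloring.

For $\gamma,\gamma'$ in one $S^r$-component of the product, $(\dagger)$ holds,
and the entries of $f^Rg$ have absolute value at most $\exp(O(r^{e+1}))$ at
every grid point. The Lagrange interpolation polynomials of the grid have
coefficients of size $\exp(O(r\log r))$. So each entry of $f^Rg$ has $O(r^e)$
integer coefficients, each of absolute value at most $\exp(O(r^{e+1}))$. There
are $\exp(O(r^{2e+1}))$ such $g$, and this bounds the size of a component.
\end{proof}

\section{Normal series and generic hyperfiniteness}

In this section, $\Gamma\car X$ is a flexible Borel action with orbit
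equivalence relation $E$.

\begin{defn}
Let $N$ be a normal subgroup of $\Gamma$. A set $T\subseteq\Gamma$ is
\textbf{$N$-small} if $T\subseteq A\Delta$ for some finite $A\subseteq\Gamma$
and some finitely generated $\Delta\le N$. A relation on $X$ is $N$-small if it
is contained in $\widehat T$ for an $N$-small set $T$. The action is
\textbf{hyperfinite over $N$} if $E$ is an increasing union of $N$-small Borel
equivalence relations.
\end{defn}

Since $N$ is normal, the $N$-small sets are closed under products, inverses and
finite unions. An $N$-small subset of $N$ lies in a finitely generated subgroup
of $N$. The action is hyperfinite over $\Gamma$, as witnessed by the orbit
relations of finitely generated subgroups. We will descend the normal series one
step at a time.

\begin{lem}\label{retract}
Let $F$ be an $N$-small Borel equivalence relation. Then there are
$A\Subset\Gamma$, a finitely generated $\Delta\le N$, and a Borel map
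$p:X\to X$ with $p(x)\in Ax$ which sends each $F$-class into a single
$\Delta$-orbit.
\end{lem}
\begin{proof}
Choose a finite set $A_0$ and a finitely generated $\Delta\le N$ with
$F\subseteq\widehat{A_0\Delta}$. After enlarging $\Delta$, we may assume that
$A_0\cap N=\{1\}$. The Schreier graph of $A_0\setminus\{1\}$ on $\Gamma/N$ has
bounded degree and no loops. So there is a function $b:\Gamma\to\N$ with finite
image, constant on cosets of $N$, such that $b(a\gamma)\ne b(\gamma)$ for all
$a\in A_0\setminus\{1\}$ and all $\gamma$.

Let $c$ be a Borel function $\Omega$-modelled on $b$, where $\Omega$ contains
$A_0$ and a finite generating set of $a\Delta a^{-1}$ for each $a\in A_0$. Then
$c$ is invariant under these subgroups. For $a\in A_0$ and $\delta\in\Delta$, we
thus have $c(a\delta x)=c(ax)$, and this differs from $c(x)$ unless $a=1$. It
follows that the points of $[x]_F$ at which $c$ is least all lie in one
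$\Delta$-orbit. There is some $a\in A_0$ such that $a^{-1}x$ is in that orbit.
Put $p(x)=a^{-1}x$ for the first such $a$, and $A=A_0\cup A_0^{-1}$.
\end{proof}

A coloring of a quotient $\Gamma/N'$ need not be realized by an $N'$-invariant
coloring of $X$. The next lemma shows that invariance under finitely many
elements of $N'$ is enough for our purposes.

\begin{lem}\label{lift}
Let $N'$ be normal in $\Gamma$, and let $\Delta\le\Gamma$ be a subgroup whose
image in $\Gamma/N'$ has asymptotic dimension $d<\infty$. Let $S\subseteq\Delta$
be symmetric and $N'$-small, with $1\in S$. Then $X$ has a Borel
$(d+1)$-coloring for which the relation of lying in the same $S$-component is
$N'$-small.
\end{lem}
\begin{proof}
Bars denote images in $Q=\Gamma/N'$. The set $\bar S$ is a finite subset of
$\bar\Delta$. By coloring each right coset of $\bar\Delta$, we obtain a
$(d+1)$-coloring $b$ of $Q$ and a finite set $B\subseteq Q$ such that the
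$\bar S$-component of each $q$ lies in $Bq$. Choose a finite set
$D\subseteq\Gamma$ with $1\in D$ and $\bar D=\bar SB$. The set $D^{-1}SD\cap N'$
lies in a finitely generated subgroup $\Delta'\le N'$.

Let $c$ be a Borel function $\Omega$-modelled on $\gamma\mapsto b(\bar\gamma)$,
where $\Omega$ contains $D$ and a finite generating set of $g\Delta'g^{-1}$ for
each $g\in D$. Then $c(g\delta x)=c(gx)$ for $g\in D$ and $\delta\in\Delta'$.
Fix $x\in X$, and choose $q\in Q$ such that $c(gx)=b(\bar gq)$ for all $g\in D$.

We claim that every point of the $S$-component of $x$ has the form $g\delta x$,
where $g\in D$, $\delta\in\Delta'$, and $\bar gq$ is in the $\bar S$-component
of $q$. This holds for $x$ itself. Suppose that it holds for $y=g\delta x$, and
that $c(sy)=c(y)$ for some $s\in S$. Since $\bar g\in B$, there is $h\in D$ with
$\bar h=\bar s\bar g$. Then $h^{-1}sg\in\Delta'$, so $sy\in h\Delta'x$, and
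\[
    b(\bar hq)=c(hx)=c(sy)=c(y)=c(gx)=b(\bar gq).
\]
Thus $\bar hq$ is also in the component of $q$, which proves the claim. So the
$S$-component of every $x$ lies in $D\Delta'x$.
\end{proof}

\begin{prop}\label{descend}
Let $N'\le N$ be normal subgroups of $\Gamma$ such that $N/N'$ is locally of
finite asymptotic dimension. If the action is hyperfinite over $N$, then it is
hyperfinite over $N'$.
\end{prop}
\begin{proof}
Write $E$ as an increasing union of $N$-small Borel equivalence relations $E_j$,
and $\Gamma$ as an increasing union of sets $S_j\Subset\Gamma$. Let $A_j$,
$\Delta_j$ and $p_j$ be given by Lemma~\ref{retract} for $E_j$. Let $K_j-1$ be
the asymptotic dimension of the image of $\Delta_j$ in $N/N'$, and put
$L_j=3K_{j+1}$. All these numbers are fixed before any coloring is chosen.

We recursively build a tower in which $R_j$ and $B_j$ are $N'$-small and
contained in $E_j$. Put
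\[
    R_j=(\widehat{S_j}\cap E_j)\cup B_{j-1}^2,
\]
omitting the last term when $j=0$. Choose a symmetric $N'$-small set $T\ni1$
with $R_j^{2L_j+3}\subseteq\widehat T$, and put $S=A_jTA_j\cap\Delta_j$. If
$(x,y)\in R_j^{2L_j+3}$, then $p_j(y)$ lies in both $A_jTA_j\,p_j(x)$ and
$\Delta_j\,p_j(x)$. By freeness, $p_j(y)\in S\,p_j(x)$.

Let $c$ be the $K_j$-coloring given by Lemma~\ref{lift} for $\Delta_j$ and $S$,
and put $c_j=c\circ p_j$. Then $p_j$ sends each $j$-cell into an $S$-component
of $c$. Hence $P_j$ is $N'$-small, and so is $B_j$. Both are contained in $E_j$,
because $R_j$ is. This completes the recursion.

The union of the $R_j$ is $E$, so we have a tower satisfying condition (a) of
Theorem~\ref{tower}. The equivalence relations given by that theorem are
$N'$-small.
\end{proof}

Together with Proposition~\ref{flexible}, the following implies
Theorem~\ref{main}.

\begin{thm}
If $\Gamma$ is as in Theorem~\ref{main}, then every flexible Borel action of
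$\Gamma$ is hyperfinite.
\end{thm}
\begin{proof}
By $\ell$ applications of Proposition~\ref{descend}, we can write $E$ as an
increasing union of $N_\ell$-small Borel equivalence relations $E_k$. Let
$S_k\Subset\Gamma$ increase to $\Gamma$, and let $G_k$ be the graph
$\widehat{S_k}\cap E_k$ with its loops removed. These graphs increase and have
bounded degree, and the connectedness relation of their union is $E$. Let the
integer $C$ witness that $N_\ell$ has polynomial dimension. By
Theorem~\ref{borel}, it suffices to show that each $G_k$ has polynomial Borel
dimension with exponent $C+1$.

Let $A$, $\Delta$ and $p$ be given by Lemma~\ref{retract} for $E_k$, and put
$S=AS_kA\cap\Delta\Subset N_\ell$. By freeness, $p$ sends the edges of $G_k$
into $\widehat S$. For large $r$, there is an $r^C$-coloring of $N_\ell$ whose
$S^r$-components have size at most $V=2^{r^C}$. Copy it to the right cosets of
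$N_\ell$ to get a coloring $b$ of $\Gamma$ with the same property.

Let $c$ be a Borel function which is $S^{rV}$-modelled on $b$. The
$S^r$-components of $c$ also have size at most $V$. Indeed, a connected
monochromatic set of $V+1$ points containing $x$ would lie in $S^{rV}x$, and
would be copied to such a set for $b$. The map $p$ is at most $|A|$-to-one, and
it sends each $r$-component of $c\circ p$ in $G_k$ into an $S^r$-component of
$c$. So these $r$-components have size at most $|A|V$, which is at most
$2^{r^{C+1}}$ for large $r$.
\end{proof}

\end{document}
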